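\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\renewcommand{\S}{{\mathcal S}}
\def\B{{\mathcal B}}
\def\D{{\mathcal D}}
\def\E{{\mathcal E}}
\def\G{{\mathcal G}}
\def\HH{{\mathcal H}}
\def\N{{\mathcal N}}
\def\PP{{\mathcal P}}
\def\R{{\mathcal R}}
\def\T{{\mathcal T}}
\def\W{{\mathcal W}}
\def\cc{{\mathfrak c}}
\def\ep{\varepsilon}
\def\si{\sigma}
\def\GL{{\rm GL}}

\begin{document}

\title[]{Twists by Dirichlet characters and non-automorphic \\ Euler products of degree at least 5}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract.} In every degree $d\geq5$ we construct Euler products which are not automorphic, although almost all their twists by Dirichlet characters are entire and satisfy the expected functional equation. The local factors can be chosen either non-rational or, for integer $d$, tempered of degree $d$.

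\vskip.5cm
\section{Introduction}

\smallskip
Let
\[
F(s)=\sum_{n=1}^\infty\frac{a(n)}{n^s}=\prod_pF_p(s)
\]
be an Euler product, and let $F^\chi(s)=\sum_n a(n)\chi(n)n^{-s}$ be its twist by a primitive Dirichlet character $\chi$. In low degree the functional equations of the twists impose strong conditions on $F$. Kaczorowski and Perelli \cite{KP} proved this for the local factors of a function $F$ of degree 2 and integer conductor $q_F$ in the Selberg class $\S$. If the twists modulo powers of the primes $p\nmid q_F$ satisfy functional equations of degree 2, then $F_p(s)^{-1}$ is a polynomial in $p^{-s}$ for all these primes. When the local factors and the functional equations have the standard shape, the converse theorems of Weil \cite{Wei} and of Jacquet, Piatetski-Shapiro and Shalika \cite{JPSS} give automorphy in degrees 2 and 3.

\smallskip
Cogdell and Piatetski-Shapiro \cite{CPS} conjectured that characters suffice in every degree. Let $\Pi$ be an irreducible admissible representation of $\GL_d(\mathbb A_{\mathbb Q})$ with automorphic central character, whose $L$-function converges in a half-plane. Suppose that all the completed twists $\Lambda(s,\Pi\otimes\chi)$ are entire, are bounded in vertical strips and satisfy the standard functional equation. The conjecture then predicts an automorphic representation which agrees with $\Pi$ at almost all places.

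\smallskip
We show that from degree 5 on, the expected functional equations for almost all twists imply neither a polynomial Euler product nor automorphy. We write $c_\chi$ for the conductor of $\chi$. Given $A>0$, we call a set of non-trivial primitive characters {\it $A$-thin} if it contains $O(Z^2(\log Z)^{-A})$ characters with $c_\chi\leq Z$. There are $\asymp Z^2$ primitive characters with $c_\chi\leq Z$, so such a set has density zero.

\medskip
{\bf Theorem 1.} {\sl Let $d\geq5$ be real, let $A>0$, and for every primitive character $\chi$ let $\omega_\chi$ be a given complex number of modulus $1$. For every sufficiently large $\mu$ there exists $F\in\S$ with the following properties.

{\rm (i)} No local factor $F_p(s)$ is a rational function of $p^{-s}$.

{\rm (ii)} Every twist $F^\chi$ is entire, belongs to $\S$ and satisfies
\begin{equation}
\label{FE}
\gamma_\chi(s)F^\chi(s)=\omega_\chi\,\overline{\gamma_\chi}(1-s)\,\overline{F^\chi}(1-s),
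\end{equation}
where
\begin{equation}
\label{gam}
\gamma_\chi(s)=\Big(\frac{c_\chi}{\pi d}\Big)^{ds/2}\,\Gamma\Big(\frac{ds}{2}+\mu_\chi\Big),\qquad \mu_\chi\geq\mu.
\end{equation}
In particular, $F^\chi$ has degree $d$ and conductor $c_\chi^d$.

{\rm (iii)} We have $\mu_\chi=\mu$ for all $\chi$ outside an $A$-thin set.}

\medskip
In the language of \cite{KP}, this function has conductor 1 and is twist-regular at every prime. Hence the theorems of that paper have no analogue in any degree $d\geq5$. Note that $d$ need not be an integer. The main difficulty lies in (iii), because a large $\mu_\chi$ increases the analytic conductor and so weakens the constraint imposed by \eqref{FE}.

\smallskip
For integer $d$ we can require instead that all the local factors and all the functional equations are the standard ones.

\medskip
{\bf Theorem 2.} {\sl Let $d\geq5$ be an integer and let $A>0$. There exists an irreducible admissible representation $\Pi=\otimes_v\Pi_v$ of $\GL_d(\mathbb A_{\mathbb Q})$, with trivial central character, tempered at every place and unramified at every prime, with the following properties.

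{\rm (i)} For every primitive $\chi$, the function $\Lambda(s,\Pi\otimes\chi)$ continues to $\mathbb C$ with at most a pole at $s=1/2$, is bounded in vertical strips away from this point, and satisfies
\[
\Lambda(s,\Pi\otimes\chi)=\epsilon(s,\Pi\otimes\chi)\,\Lambda(1-s,\widetilde\Pi\otimes\overline\chi).
\]

{\rm (ii)} $\Lambda(s,\Pi\otimes\chi)$ is entire for all $\chi$ outside an $A$-thin set.

{\rm (iii)} No automorphic representation agrees with $\Pi$ at almost all places.}

\medskip
Theorem 2 stops short of disproving the conjecture of Cogdell and Piatetski-Shapiro, since a thin set of twists may have a pole at $s=1/2$, of an order depending on $\chi$. It shows that for every $d\geq5$ the conjecture becomes false once these poles are allowed. In degree 2, by contrast, the converse theorem tolerates poles of the ramified twists; see Booker and Krishnamurthy \cite{BK}.

\smallskip
The following heuristic count, of the kind described by Booker, Lee and Zubrilina \cite{BLZ} in degree 2, explains the range of $d$. The coefficients with $n\leq X$ are constrained by the twists by $\chi(n)n^{it}$ with $c_\chi(1+|t|)\leq X^{2/d}$. This gives about $X^{4/d}$ equations, while the unknowns $a(p)$ number about $X/\log X$. The natural range is therefore $d>4$, and Theorem 2 covers every integer in it. We do not treat $d=4$. For real degrees we reach the whole range conditionally.

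\medskip
{\bf Theorem 3.} {\sl Assume the Riemann Hypothesis for Dirichlet $L$-functions. Then Theorem $1$ holds for every real $d>4$.}

\medskip
The arithmetic input is Lemma 5, a lower bound of large sieve type over the primes. It says that, after a thin set is removed, the characters of conductor up to $X^\theta$ are quantitatively linearly independent on the primes of size $X$, for some $\theta>2/5$. Estimating the Gram matrix entry by entry gives only $\theta<1/4$, even under the Riemann Hypothesis. We pass this barrier by using a random set of discarded characters to measure the off-diagonal part of the matrix. The Euler product is then obtained from a fixed point theorem, arranged so as to absorb the loss of any power of $\log X$.

\smallskip
Some ideas come from elsewhere. Sampling inequalities for a function and its transform, and the summation formulae dual to them, are the theme of Kulikov, Nazarov and Sodin \cite{KNS}. Selecting a random submatrix to gain invertibility goes back to Bourgain and Tzafriri \cite{BT}. The truncation which gives the Ramanujan bound is in the spirit of Kashin's representations; see \cite{LV}.

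\section{Notation}

\smallskip
We put $s=\si+it$, $\overline f(s)=\overline{f(\overline s)}$ and $\ell(n)=1+\log n$. A {\it $\gamma$-factor} is a function
\[
\gamma(s)=Q_0^s\prod_{\nu=1}^{r}\Gamma(\lambda_\nu s+\mu_\nu),\qquad Q_0>0,\quad\lambda_\nu>0,\quad\Re\mu_\nu\geq0.
\]
Its degree is $d=2\sum\lambda_\nu$ and its conductor is $(2\pi)^dQ_0^2\prod\lambda_\nu^{2\lambda_\nu}$. A Dirichlet series $F$ is in $\S$ if it has the following four properties.
\begin{itemize}
\item $a(n)\ll n^\ep$ for every $\ep>0$.
\item $(s-1)^mF(s)$ is entire of finite order for some integer $m\geq0$.
\item $\gamma(s)F(s)=\omega\overline\gamma(1-s)\overline F(1-s)$ for some $\gamma$-factor and some $|\omega|=1$.
\item $\log F(s)$ is a Dirichlet series supported on the prime powers, with coefficients $O(n^\vartheta)$ for some $\vartheta<1/2$.
\end{itemize}

\smallskip
The letters $\chi,\chi',\psi$ denote primitive characters, the trivial one included, and $(\chi\psi)^*$ is the primitive character inducing $\chi\psi$. We write $\cc(\chi,t)=c_\chi(1+|t|)$. Until Section 6, $\eta>0$ is a sufficiently small absolute constant and
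\[
\theta=2/5+\eta.
\]
To an integer $j$ we attach
\[
X=e^j,\qquad Q=X^\theta,\qquad \PP_j=\{p:X<p\leq e^{2\pi}X\},
\]
\[
\Xi_j=\{(\chi,k):k\in\mathbb Z,\ \cc(\chi,k)\leq Q\}.
\]
Note that $|\Xi_j|\leq 2Q^2$. For a vector $z=(z_{\chi,k})$ we put
\[
D_z(n)=\sum_{\chi,k}z_{\chi,k}\,\chi(n)n^{ik}.
\]
Vectors carry the Euclidean norm and matrices the operator norm. Finally, let
\[
\Delta(\psi,k)=\frac1{2\pi}\sum_{p\in\PP_j}\frac{\log p}{p}\psi(p)p^{ik}-\begin{cases}1&\text{if $\psi=1$ and $k=0$}\\0&\text{otherwise,}\end{cases}
\]
and let $\mathbf M$ be the Hermitian matrix on $\Xi_j$ with entry $\Delta((\overline\chi\chi')^*,k'-k)$ in row $(\chi,k)$ and column $(\chi',k')$. The primes in $\PP_j$ exceed all the conductors occurring in $\Xi_j$. Hence
\begin{equation}
\label{gram}
S^*S=I+\mathbf M,\qquad\text{where}\qquad Sz=\Big(\Big(\frac{\log p}{2\pi p}\Big)^{1/2}D_z(p)\Big)_{p\in\PP_j}.
\end{equation}

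\section{Lemmas}

\smallskip
The first five lemmas concern characters and primes.

\medskip
{\bf Lemma 1.} {\it Let $\lambda>1$ be fixed and $j\geq-1$. For every $z$ we have
\begin{equation}
\label{LS1}
\sum_{X<n\leq e^{2\pi}X}\frac{|D_z(n)|^2}{n}\ll(j+2)^2\sum_{\chi,k}\Big(1+\frac{\cc(\chi,k)^{2\lambda}}{X^\lambda}\Big)|z_{\chi,k}|^2.
\end{equation}
If $j\geq1$, $z$ is supported on $\Xi_j$ and $\T\subset\PP_j$, then for every $\ep>0$}
\begin{equation}
\label{LS2}
\sum_{p\in\T}|D_z(p)|^2\ll\big(Q^2+|\T|QX^\ep\big)\|z\|^2.
\end{equation}

\medskip
{\it Proof.} Suppose first that $z$ is supported on $c_\chi\leq C$, $|k|\leq T$, with $T\geq1$. By the dual form of the hybrid large sieve \cite[Ch.~7]{Mon}, the left side of \eqref{LS1} is $\ll(j+2)(1+C^2T/X)\|z\|^2$. Summing over dyadic $C$ we obtain the bound $(j+2)^2(1+Y^2/X)\|z\|^2$ when $z$ is supported on $\cc(\chi,k)\leq Y$. Now \eqref{LS1} follows on splitting $z$ at the points $Y=2^\nu\sqrt X$, $\nu\geq0$, and applying Cauchy's inequality.

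\smallskip
For \eqref{LS2} we dualize and extend the sum to all characters modulo $c\leq Q$ and all $|k|\leq Q/c$. By orthogonality,
\[
\sum_{(\chi,k)\in\Xi_j}\Big|\sum_{p\in\T}y_p\chi(p)p^{ik}\Big|^2\leq3Q\sum_{p,p'\in\T}|y_py_{p'}|\,\#\{c\leq Q:c\mid p-p'\}.
\]
The divisor bound completes the proof. \qed

\medskip
{\bf Lemma 2.} {\it Let $\psi$ have conductor $r$. The number of $\chi$ with $c_\chi\leq C$ such that $(\chi\psi)^*$ has conductor at most $C'$ is at most $d_3(r)CC'/r$.}

\medskip
{\it Proof.} Write the conductors of $\chi$ and $(\chi\psi)^*$ as $gc_1$ and $gc_2$ with $(c_1,c_2)=1$. At a prime where these two conductors have different valuations, $r$ has the larger one. Hence $c_1c_2\mid r$. Moreover $r\mid gc_1c_2$, so $r=c_1c_2c_3$ with $c_3\mid g$. The quotient of two characters $\chi$ with the same $g,c_1,c_2$ has conductor dividing $g$, so there are at most $g$ of them. Since $g^2\leq CC'/(c_1c_2)$, the sum of $g$ over the possible multiples of $c_3$ is at most $CC'/r$. \qed

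\medskip
We shall use the following density estimate. Put
\[
\kappa(v)=\Big(\frac{12}5+\eta\Big)v\quad\text{for }0\leq v<\frac14,\qquad\kappa(v)=\frac{3v}{1+v}\quad\text{for }\frac14\leq v\leq\frac12.
\]
For $R\geq1$ and $T\geq2$, the total number of zeros $\rho$ of the functions $L(s,\psi)$, $c_\psi\leq R$, with $\Re\rho\geq1-v$ and $|\Im\rho|\leq T$ is
\begin{equation}
\label{dens}
\ll(R^2T)^{\kappa(v)}\log^{14}(RT).
\end{equation}
This follows from Montgomery \cite[Theorem 12.2]{Mon} for $v\leq1/6$ and for $v\geq1/4$. In the remaining range it follows from the bound $(R^2T)^{12v/5+\ep}$ of Huxley \cite{Hux}.

\smallskip
Let $v$ run over $1/2$ and the multiples of $1/j$ in $[0,1/2)$. We put $\Delta_{1/2}(\psi,k)=j^2X^{-1/2}$, and for $v<1/2$
\[
\Delta_v(\psi,k)=X^{-v}\sum_\rho\frac1{1+|k+\Im\rho|}.
\]
Here $\rho$ runs over the zeros of $L(s,\psi)$ with $v\leq1-\Re\rho<\min(v+1/j,1/2)$ and $|\Im\rho|\leq X$.

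\medskip
{\bf Lemma 3.} {\it Let $1\leq R\leq X$ and $2\leq T\leq\sqrt X$. For $c_\psi\leq R$ and $|k|\leq T$ we have
\begin{equation}
\label{maj}
\Delta(\psi,k)\ll\sum_v\Delta_v(\psi,k)\qquad\text{and}\qquad\Delta_v(\psi,k)\ll j^2X^{-v}.
\end{equation}
Moreover}
\begin{equation}
\label{majsum}
\sum_{c_\psi\leq R}\sum_{|k|\leq T}\Delta_v(\psi,k)\ll j^{16}X^{-v}(R^2T)^{\kappa(v)}.
\end{equation}

\medskip
{\it Proof.} Let $\delta_\psi$ be 1 if $\psi=1$ and 0 otherwise. For $X\leq x\leq e^{2\pi}X$ the explicit formula \cite[Ch.~5]{IK} gives
\[
\sum_{X<n\leq x}\Lambda(n)\psi(n)=\delta_\psi(x-X)-\sum_{|\Im\rho|\leq X}\frac{x^\rho-X^\rho}{\rho}+O(j^2).
\]
We insert the weight $n^{ik-1}/2\pi$ by partial summation. Since $k$ is an integer, the main term gives exactly the quantity subtracted in the definition of $\Delta(\psi,k)$. A zero $\rho$ contributes $O(X^{\Re\rho-1}/(1+|k+\Im\rho|))$, and there are $O(j)$ zeros in each horizontal strip of height 1. The error term, the higher prime powers and the zeros with $\Re\rho\leq1/2$ therefore contribute $O(j^2X^{-1/2})$. This proves \eqref{maj}.

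\smallskip
For $v=1/2$ the bound \eqref{majsum} is trivial. For $v<1/2$ we use
\[
\sum_{|k|\leq T}\frac1{1+|k+\Im\rho|}\ll\frac{jT}{T+|\Im\rho|}
\]
and apply \eqref{dens} at the heights $2^\nu T$, recalling that $\kappa(v)\leq1$. Replacing $v$ by $v+1/j$ costs only a constant factor. \qed

\medskip
{\bf Lemma 4.} {\it Let $A,A_1>0$. For every large $j$ there is a set $\B_j$ of characters with $j<c_\chi\leq Q$ which has the following properties. We call good the characters with $c_\chi\leq Q$ which are not in $\B_j$.

{\rm (i)} Uniformly in $Z\geq1$, the set $\B_j$ contains $O(Z^2j^{-A-1})$ characters with $c_\chi\leq Z$.

{\rm (ii)} Let $\chi$ be good. The submatrix of $\mathbf M$ formed by the rows $(\chi,k)$ and by the columns $(\chi',k')$ with $\chi'$ good and $c_{\chi'}\leq c_\chi X^\eta$ has norm at most $j^{-A_1}$.

{\rm (iii)} The principal submatrix of $\mathbf M$ corresponding to the good characters of conductor at most $X^\eta$ has norm at most $j^{-A_1}$.}

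\medskip
{\it Proof.} Put $R_0=X^{1/1000}$. We call an entry of $\mathbf M$ {\it near} if $(\overline\chi\chi')^*$ has conductor at most $R_0$, and {\it far} otherwise.

\smallskip
We first treat the near entries. With $R=R_0$ and $T=2Q$, the right side of \eqref{majsum} is $\ll j^{16}X^{-v/50}$. Let $D$ be a large constant. Let $\R$ be the set of conductors $r\leq R_0$ of the characters $\psi$ for which $L(s,\psi)$ has a zero with $\Re\rho\geq1-D(\log j)/j$ and $|\Im\rho|\leq X$. If $D$ is large in terms of $A_1$, Lemma 3 gives
\begin{equation}
\label{near}
\sum_{\substack{c_\psi\leq R_0\\ c_\psi\notin\R}}\ \sum_{|k|\leq2Q}|\Delta(\psi,k)|\leq\tfrac12j^{-A_1}.
\end{equation}
By \eqref{dens} we have $|\R|\ll j^{O(D)}$. By Siegel's theorem and the Vinogradov--Korobov zero-free region, all elements of $\R$ exceed any fixed power of $j$ once $j$ is large.

\smallskip
We put into $\B_j$ every $\chi$ with $c_\chi\leq Q$ such that $(c_\chi,r)\geq\sqrt r$ for some $r\in\R$. These characters have $c_\chi>j$, and the number of them with $c_\chi\leq Z$ is at most $Z^2\sum_{r\in\R}d(r)r^{-1/2}\ll Z^2j^{-A-1}$. The conductor $r$ of $(\overline\chi\chi')^*$ divides $c_\chi c_{\chi'}$, so $r\leq(c_\chi,r)(c_{\chi'},r)$. Hence $r\notin\R$ if $\chi$ and $\chi'$ are good.

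\smallskip
For fixed $\chi$ the map $\chi'\mapsto(\overline\chi\chi')^*$ is injective. Each pair $\chi,\chi'$ gives a Toeplitz block of $\mathbf M$, whose norm is at most $\sum_{|k|\leq2Q}|\Delta((\overline\chi\chi')^*,k)|$. Thus by \eqref{near} the near entries contribute at most $\frac12j^{-A_1}$ to the norm in (ii). In (iii) all the entries are near, and the claim follows from \eqref{near} and Schur's test.

\smallskip
We now treat the far entries. Let $\mathbf M_\chi^{\rm far}$ be the matrix of the far entries in the rows $(\chi,k)$ and in all the columns with $c_{\chi'}\leq c_\chi X^\eta$. We claim that for $1\leq C\leq2Q$
\begin{equation}
\label{far}
\sum_{C/2<c_\chi\leq C}\|\mathbf M_\chi^{\rm far}\|\ll C^2X^{-2\eta}.
\end{equation}
Granting this, we add to $\B_j$ the characters with $\|\mathbf M_\chi^{\rm far}\|>X^{-\eta}$. There are $O(Z^2X^{-\eta})$ of them with $c_\chi\leq Z$, hence none with $c_\chi\leq j$, and the lemma follows.

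\smallskip
To prove \eqref{far} we majorize the entries by \eqref{maj} and split into $O(j^3)$ pieces. In each piece $v$ is fixed, $C'/2<c_{\chi'}\leq C'$, and $\psi=(\overline\chi\chi')^*$ satisfies $R/2<c_\psi\leq R$. Here $1\leq C'\leq2CX^\eta$ and $R_0<R\leq2CC'$. Put
\[
T=\frac QC,\qquad T'=\frac{Q}{\min(C,C')},\qquad H=\frac{RC}{C'}.
\]
Then
\begin{equation}
\label{HT}
R^2T'\ll X^{2\eta}H^2T,\qquad H\gg X^{1/1000-\eta},\qquad HT^2\leq2Q^2.
\end{equation}
Let $\mathbf P_\chi$ be the matrix with entries $\Delta_v(\psi,k'-k)$ given by the piece. Let $\Sigma_\chi$ be the sum of $\Delta_v(\psi,k)$ over $|k|\leq4T'$ and over the $\psi$ which occur for $\chi$. The Toeplitz bound and the Hilbert--Schmidt bound give, respectively,
\[
\|\mathbf P_\chi\|\leq\Sigma_\chi\qquad\text{and}\qquad\|\mathbf P_\chi\|^2\ll Tj^2X^{-v}\,\Sigma_\chi,
\]
because $\mathbf P_\chi$ has $O(T)$ rows. By Lemma 2, \eqref{majsum} and \eqref{HT},
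\[
\frac1{C^2}\sum_\chi\Sigma_\chi\ll X^{O(\eta)}H^{-1}X^{-v}(H^2T)^{\kappa(v)}.
\]
Write $H=X^h$, $T=X^\tau$ and
\[
y=\kappa(v)(2h+\tau)-h-v+\min(0,\tau-v).
\]
We use the first bound for $\|\mathbf P_\chi\|$ if $\tau\geq v$, and the second one with Cauchy's inequality if $\tau<v$. This shows that \eqref{far} holds for small $\eta$, provided $y\leq-1/1000+O(\eta)$.

\smallskip
In view of \eqref{HT} it is enough to prove that, when $\eta=0$,
\[
y\leq-\min(h,1/100)\qquad\text{for}\quad h,\tau\geq0,\quad h+2\tau\leq4/5.
\]
For $v\leq1/4$ we have
\[
y\leq-(1-4v)h+4v\Big(\frac h5+\frac{3\tau}5-\frac14\Big),
\]
and $h/5+3\tau/5\leq6/25$, which gives the claim. For $v\geq1/4$ the quantity $y$ increases with $h$, so we may take $h=4/5-2\tau$. Then $y$ is piecewise linear in $\tau$. Its maximum is attained at $\tau=0$, at $\tau=2/5$, or at $\tau=v$ if $v\leq2/5$. At these points $y$ is at most
\[
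\frac{24v}{5(1+v)}-\frac45-2v,\qquad\frac{v(1/5-v)}{1+v},\qquad-\frac{8v^2-5v+4/5}{1+v},
\]
respectively. On $[1/4,1/2]$ the first expression is at most $-1/5$ and the second is at most $-1/100$. The third is at most $-1/80$, because $8v^2-5v+4/5\geq3/160$. \qed

\medskip
Lemma 4 does not bound the norm of $\mathbf M$, since $\mathbf M$ has about $Q^2$ blocks of rows. It nevertheless suffices for the following lower bound.

\medskip
{\bf Lemma 5.} {\it For every $A>0$ there exist an $A$-thin set $\E$ and a constant $B>0$ with the following property. If $j$ is large and $z$ is supported on
\[
\Xi_j^*=\{(\chi,k)\in\Xi_j:\ \chi\notin\E\ \text{ or }\ c_\chi\leq j\},
\]
then}
\[
\sum_{p\in\PP_j}\frac{|D_z(p)|^2}{p}\geq j^{-B}\|z\|^2.
\]

\medskip
{\it Proof.} Apply Lemma 4 with a constant $A_1\geq2$ to be chosen later, and put $\ep_j=j^{-A_1}$. Let $\G_0$ be the set of good characters with $c_\chi\leq X^\eta$. For $1\leq\nu\leq1/\eta$ let $\G_\nu$ be the set of those with $X^{\nu\eta}<c_\chi\leq X^{(\nu+1)\eta}$. For $\chi\in\G_\nu$ let $\mathbf M_\chi$ be the submatrix of $\mathbf M$ with the rows $(\chi,k)$ and the columns belonging to $\G_0\cup\dots\cup\G_\nu$. By Lemma 4 (ii) we have $\|\mathbf M_\chi\|\leq\ep_j$.

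\smallskip
Form a random set $\D$, the same for all $j$, by including each non-trivial $\chi$ independently with probability $\pi_\chi=(\log 3c_\chi)^{-A}$. Almost surely $\D$ is $A$-thin, by Chebyshev's inequality and the Borel--Cantelli lemma.

\smallskip
We use the matrix Chernoff inequality \cite[Theorem 1.1]{Tro} in the following form. Take finitely many independent positive semidefinite random $n\times n$ matrices of norm at most $\ep$, whose expectations add up to $I$. Then the least eigenvalue of their sum exceeds $1/2$ with probability at least $1-ne^{-1/(8\ep)}$. For $\nu\geq1$ let
\[
\mathbf Y=\ep_jI+\sum_{\chi\in\G_\nu}\pi_\chi\mathbf M_\chi^*\mathbf M_\chi.
\]
We apply the inequality to the matrices $1_{\chi\in\D}\mathbf Y^{-1/2}\mathbf M_\chi^*\mathbf M_\chi\mathbf Y^{-1/2}$, $\chi\in\G_\nu$, together with the constant matrix $\ep_j\mathbf Y^{-1}$ cut into $\lceil1/\ep_j\rceil$ equal parts. All of them have norm at most $\ep_j$. The probability of failure is $O(Xe^{-j^2/8})$, which is summable over $j$ and $\nu$. Moreover $\pi_\chi\geq j^{-A}$ for $c_\chi\leq Q$. We may therefore fix an $A$-thin set $\D$ such that
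\begin{equation}
\label{sample}
\tfrac12j^{-A}\sum_{\chi\in\G_\nu}\|\mathbf M_\chi y\|^2\leq\ep_j\|y\|^2+\sum_{\chi\in\G_\nu\cap\D}\|\mathbf M_\chi y\|^2
\end{equation}
for all large $j$, all $\nu\geq1$ and all vectors $y$.

\smallskip
Let $\E$ be the union of $\D$ and of the sets $\B_j$ for large $j$. A character with $c_\chi>\sqrt Z$ can lie in $\B_j$ only if $j\geq\log Z$. Hence $\E$ is $A$-thin by Lemma 4 (i).

\smallskip
Let $z$ be supported on $\Xi_j^*$. Then $z$ involves only good characters. Write $z=\sum_\nu z_\nu$, with $z_\nu$ supported on $\G_\nu$, and put
\[
y_\nu=z_0+\dots+z_\nu,\qquad u_\nu=\|Sy_\nu\|^2+\ep_j\|z\|^2.
\]
Let $\nu\geq1$ and $\chi\in\G_\nu$. By \eqref{gram}, the $\chi$-block of $S^*Sy_\nu$ is the sum of $\mathbf M_\chi y_\nu$ and the $\chi$-block of $z$. If $\chi\in\D$, the latter vanishes. Thus for $y=y_\nu$ the sum on the right of \eqref{sample} is at most $\|S^*Sy_\nu\|^2$. Since $\|S\|^2\ll j^3$ by \eqref{LS1}, we obtain
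\[
\|z_\nu\|^2\leq2\|S^*Sy_\nu\|^2+2\sum_{\chi\in\G_\nu}\|\mathbf M_\chi y_\nu\|^2\ll j^{A+3}u_\nu,
\]
and consequently
\[
u_{\nu-1}\ll u_\nu+j^3\|z_\nu\|^2\ll j^{A+6}u_\nu.
\]
Moreover $\|z_0\|^2\leq2u_0$ by Lemma 4 (iii). Descending from the largest $\nu$, we find that
\[
\|z\|^2\ll j^{B_1}\big(\|Sz\|^2+j^{-A_1}\|z\|^2\big),\qquad B_1=(A+6)/\eta.
\]
The exponent $B_1$ does not depend on $A_1$. We choose $A_1=B_1+1$, and the lemma follows with $B=B_1+2$. \qed

\medskip
Next we express the functional equations as linear conditions. From now on $d$ is fixed and satisfies $d\theta>2$. We fix $\alpha,\beta,\lambda$ with
\begin{equation}
\label{par}
0<\alpha<\beta<\frac14,\qquad\frac1{2\theta}<\lambda<\min(2,d\alpha).
\end{equation}
In particular $\lambda>1$. Given a $\gamma$-factor $\gamma$ of degree $d$, a number $\omega$ of modulus 1 and an integer $m\geq0$, let $\HH(\gamma,\omega,m)$ be the real vector space of the functions
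\[
H(s)=\omega^{-1/2}\gamma(s)(s-\tfrac12)^{2m}P(s)e^{(s-1/2)^2},
\]
where $P$ is a polynomial which is real on the line $\si=1/2$. Note that $|H/\gamma|$ is symmetric about this line. We put
\[
\|H\|_\si^2=\int_{\mathbb R}|H(\si+it)|^2dt,\qquad\Phi_H(u)=\frac1{2\pi}\int_{\mathbb R}H(\tfrac34+it)e^{-itu}dt.
\]
For every $\si>0$, a shift of the contour and Plancherel's theorem give
\begin{equation}
\label{shift}
\Phi_H(u)=\frac{e^{(3/4-\si)u}}{2\pi}\int_{\mathbb R}H(\si+it)e^{-itu}dt
\end{equation}
and
\begin{equation}
\label{planch}
\|H\|_\si^2=2\pi\int_{\mathbb R}|\Phi_H(u)|^2e^{(2\si-3/2)u}du.
\end{equation}
In particular, $\Phi_H(u)$ decays faster than any exponential as $u\to+\infty$. Also $\|H\|_\si\leq\|H\|_{\si_1}+\|H\|_{\si_2}$ whenever $0<\si_1\leq\si\leq\si_2$.

\medskip
{\bf Lemma 6.} {\it Let $G(s)=\sum b(n)n^{-s}$ be absolutely convergent for $\si\geq3/4$, and suppose that
\[
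\Im\sum_{n=1}^\infty\frac{b(n)}{n^{3/4}}\Phi_H(\log n)=0\qquad\text{for all }H\in\HH(\gamma,\omega,m).
\]
Then $(s-1/2)^{2m}\gamma(s)G(s)$ continues to an entire function of finite order, bounded in vertical strips, and $\gamma(s)G(s)=\omega\overline\gamma(1-s)\overline G(1-s)$.}

\medskip
{\it Proof.} Let $\Lambda(s)=\omega^{-1/2}(s-1/2)^{2m}\gamma(s)G(s)$. The hypothesis says that
\[
\int_{(3/4)}\Lambda(s)P(s)e^{(s-1/2)^2}ds=\int_{(1/4)}\overline\Lambda(1-s)P(s)e^{(s-1/2)^2}ds
\]
for the polynomials $P$ which are real on $\si=1/2$. By linearity this holds for all polynomials. It then holds with $e^{-us}$ in place of $P(s)$, since both sides are entire functions of $u$ with the same Taylor coefficients. Call the common value $\Theta(u)$. We move the first contour to the right and the second to the left, and see that $\Theta(u)$ decays faster than any exponential as $u\to\pm\infty$.

\smallskip
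Hence $(2\pi i)^{-1}\int_{\mathbb R}\Theta(u)e^{us}du$ is entire and bounded in vertical strips. By Fourier inversion it equals $\Lambda(s)e^{(s-1/2)^2}$ for $\si\geq3/4$, and $\overline\Lambda(1-s)e^{(s-1/2)^2}$ for $\si\leq1/4$. This gives the continuation and the functional equation. The growth assertions follow from Stirling's formula and the Phragm\'en--Lindel\"of principle. \qed

\medskip
Given $\chi$ and $K\geq1$, we say that $\HH(\gamma,\omega,m)$ is {\it $K$-admissible for $\chi$} if all its elements satisfy
\begin{equation}
\label{adm}
K\,\|\cc(\chi,t)^\lambda H\|_{1/2-\alpha}\leq\|H\|_{1/2+\beta}.
\end{equation}

\medskip
{\bf Lemma 7.} {\it {\rm (i)} If
\begin{equation}
\label{ratio}
\Big|\frac{\gamma(1/2+\alpha+it)}{\gamma(1/2-\alpha+it)}\Big|\geq2K\cc(\chi,t)^\lambda\qquad\text{for all real }t,
\end{equation}
then $\HH(\gamma,\omega,0)$ is $K$-admissible for $\chi$.

{\rm (ii)} For any $\gamma$ of degree $d$ and any $\chi$ and $K$, the space $\HH(\gamma,\omega,m)$ is $K$-admissible for $\chi$ when $m$ is sufficiently large.}

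\medskip
{\it Proof.} The symmetry of $|H/\gamma|$ and \eqref{ratio} give
\[
2K\|\cc^\lambda H\|_{1/2-\alpha}\leq\|H\|_{1/2+\alpha}\leq\|H\|_{1/2+\beta}+\|H\|_{1/2-\alpha},
\]
and (i) follows.

\smallskip
For (ii), take any sequence $H_m\in\HH(\gamma,\omega,m)$ with $\|H_m\|_{1/2+\beta}=1$. By symmetry and Stirling's formula $\|H_m\|_{1/2-\beta}\ll1$. Hence $\|H_m\|_\si\ll1$ for $|\si-1/2|\leq\beta$, and the $H_m$ form a normal family in the open strip. Since $H_m$ vanishes to order $2m$ at $1/2$, the sequence tends to 0 locally uniformly there. Furthermore
\[
\|(1+|t|)^{d\alpha}H_m\|_{1/2-\alpha}\ll\|H_m\|_{1/2+\alpha}\ll1.
\]
As $\lambda<d\alpha$, these two facts give $\|\cc^\lambda H_m\|_{1/2-\alpha}\to0$, which proves (ii). \qed

\medskip
Finally we describe the Euler products. We call
\[
U(w,x)=1+wx+w^2x^2+\sum_{k\geq3}u_k(w)x^k\qquad(|w|\leq1/2)
\]
a {\it local model} if the $u_k$ are continuous, and the $k$-th coefficients of $U$ and of $1/U$ are $O(k^C)$ for some $C$, uniformly in $w$. Given $N\geq2$, let
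\[
\W=\Big\{w=(w_p)_p:\ |w_p|\leq\frac12,\quad\sum_p\frac{|w_p|^2}{\sqrt p}\ell(p)^{4N}\leq1\Big\}.
\]
This set is convex, and it is compact in the product topology. For $w\in\W$ we write
\[
F_w(s)=\prod_pU(w_p,p^{-s})=\sum_{n=1}^\infty\frac{a(n)}{n^s},\qquad\frac1{F_w(s)}=\sum_{n=1}^\infty\frac{\check a(n)}{n^s}.
\]
A sum $\sum^\flat$ is restricted to the integers $n\geq1$ with no prime factor greater than $\sqrt n$.

\medskip
{\bf Lemma 8.} {\it Uniformly for $w\in\W$, with $b=a$ or $b=\check a$, we have
\begin{equation}
\label{co1}
\sum_n\frac{|b(n)|^2}{\sqrt n}\ell(n)^{4N}\ll1\qquad\text{and}\qquad\sum_n\frac{|b(n)|}{n^{3/4}}\ell(n)^{2N-1}\ll1.
\end{equation}
Moreover}
\begin{equation}
\label{co2}
\sideset{}{^\flat}\sum_n\frac{|a(n)|^2}{\sqrt n}\ell(n)^{8N}\ll1.
\end{equation}

\medskip
{\it Proof.} We have $|b(p)|=|w_p|$, $|b(p^2)|\leq|w_p|^2$ and $b(p^k)\ll k^C$. Hence
\begin{equation}
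\label{pp}
\sum_p\sum_{k\geq2}\frac{|b(p^k)|^2}{p^{k/2}}\ell(p^k)^{8N}\ll1.
\end{equation}
Since $\ell(mn)\leq\ell(m)\ell(n)$, the first sum in \eqref{co1} is majorized by a bounded Euler product. The second bound follows from the first by Cauchy's inequality.

\smallskip
Let $n$ occur in \eqref{co2}. If every prime power dividing $n$ is at most $n^{2/3}$, then $n=n_1n_2$ with coprime $n_1,n_2\geq n^{1/3}$. Thus $\ell(n)^{8N}\ll\ell(n_1)^{4N}\ell(n_2)^{4N}$, and such $n$ contribute $O(1)$ by \eqref{co1}. Otherwise $n=p^kn_2$ with $p\nmid n_2$, $k\geq2$ and $\ell(n)\ll\ell(p^k)$. These $n$ contribute $O(1)$ by \eqref{pp} and \eqref{co1}. \qed

\section{Proof of Theorem 1}

\smallskip
We carry out the construction in a form which also serves for Theorem 2. Let $\E$ and $B$ be as in Lemma 5, put $N=B+2$, and fix a local model $U$.

\medskip
{\bf Proposition.} {\it There is a constant $K_0\geq2$ with the following property. For every $\chi$ let $\HH_\chi=\HH(\gamma_\chi,\omega_\chi,m_\chi)$ be $K_\chi$-admissible for $\chi$, where
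\begin{equation}
\label{K}
K_\chi\geq K_0\quad\text{for all }\chi,\qquad K_\chi\geq e^{c_\chi}\quad\text{for }\chi\in\E.
\end{equation}
Then there exists $w\in\W$ such that every twist $F_w^\chi$ satisfies the conclusion of Lemma $6$ with the data $\gamma_\chi,\omega_\chi,m_\chi$.}

\medskip
{\it Proof.} In this proof the implied constants depend neither on $K_0$, nor on the spaces $\HH_\chi$, nor on $w$. Let $\mathbf H=(H_\chi)$ belong to the algebraic direct sum of the $\HH_\chi$, and put
\[
\Phi_\chi=\Phi_{H_\chi},\qquad f(n)=\sum_\chi\chi(n)\Phi_\chi(\log n).
\]
Let $w,w'\in\W$, and let $a(n)$ be the coefficients of $F_w$. We define
\[
g(p)=\sum_{m<p}\frac{a(m)}{m^{3/4}}f(pm)
\]
and
\begin{equation}
\label{L}
\mathcal L(w,w',\mathbf H)=\Im\Big(\sum_p\frac{w'_p}{p^{3/4}}g(p)+\sideset{}{^\flat}\sum_n\frac{a(n)}{n^{3/4}}f(n)\Big).
\end{equation}
This expression is real-linear in $\mathbf H$ and affine in $w'$. It is continuous in $(w,w')$, because $f$ decays rapidly. By multiplicativity,
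\[
\mathcal L(w,w,\mathbf H)=\Im\sum_n a(n)n^{-3/4}f(n).
\]
By Lemmas 6 and 8 it is therefore enough to find $w$ with $\mathcal L(w,w,\mathbf H)=0$ for all $\mathbf H$. We shall prove that
\begin{equation}
\label{claim}
\text{for all $w$ and $\mathbf H$ there exists $w'\in\W$ with $\mathcal L(w,w',\mathbf H)\geq0$.}
\end{equation}

\smallskip
Let us first see that \eqref{claim} suffices. Fix $w$ and $\mathbf H_1,\dots,\mathbf H_r$. The image of $\W$ under the map $w'\mapsto(\mathcal L(w,w',\mathbf H_\nu))_{\nu\leq r}$ is a compact convex subset of $\mathbb R^r$. It contains 0, since otherwise a separating hyperplane would give a combination of the $\mathbf H_\nu$ violating \eqref{claim}. By compactness the convex set
\[
\Omega(w)=\{w'\in\W:\mathcal L(w,w',\mathbf H)=0\text{ for all }\mathbf H\}
\]
is non-empty. The correspondence $\Omega$ has closed graph. By the Fan--Glicksberg theorem \cite{Fan}, \cite{Gli}, a correspondence from a compact convex subset of a locally convex space to itself, with closed graph and non-empty convex values, has a fixed point. This gives $w\in\Omega(w)$, as required.

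\smallskip
We turn to \eqref{claim}. The plan is to find one scale at which $g$ is so large on the primes that the first sum in \eqref{L} can outweigh the second. For a family $\Psi=(\Psi_\chi)$ of functions we write
\[
\N(\Psi,y)^2=\sum_\chi\int_y^{y+1}|\Psi_\chi(u)|^2du.
\]
We may assume that $\mathbf H\neq0$. The $\Phi_\chi$ are real-analytic and decay rapidly at $+\infty$. After scaling $\mathbf H$ by a positive number we therefore have
\begin{equation}
\label{norm}
\N(\Phi,y)\leq(1+y)^{3N}\quad\text{for all }y\geq0,\quad\text{with equality at some }y=J.
\end{equation}

\smallskip
{\it Step 1. Upper bounds.} Put $\Sigma=\sum_\chi K_\chi^2\|\cc^\lambda H_\chi\|_{1/2-\alpha}^2$. By \eqref{adm} and \eqref{planch},
\[
\Sigma\leq2\pi\sum_\chi\int_{\mathbb R}|\Phi_\chi(u)|^2e^{(2\beta-1/2)u}du.
\]
The range $u\geq0$ contributes $O(1)$ by \eqref{norm}, since $\beta<1/4$. The range $u<0$ contributes at most $\sum_\chi\|H_\chi\|_{1/2-\alpha}^2\leq\Sigma/4$. Thus $\Sigma\ll1$. Using \eqref{planch} again we get $1\leq\N(\Phi,J)\ll e^{J/2}/K_0$. Hence we can make $J$ as large as we please by taking $K_0$ large.

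\smallskip
Fix a smooth function $V$ with compact support in $(0,2\pi)$, such that $0\leq V\leq1$ and $V=1$ on $[1,3]$. For an integer $j\geq-1$ and a real $y\geq0$ we expand
\[
V(u-j)\Phi_\chi(u+y)=\sum_{k\in\mathbb Z}z_{\chi,k}(y)e^{iku}\qquad(j\leq u\leq j+2\pi).
\]
From \eqref{shift} with $\si=1/2-\alpha$ and integration by parts we obtain
\[
z_{\chi,k}(y)\ll e^{(j+y)/2}\int_{\mathbb R}\frac{|H_\chi(1/2-\alpha+it)|}{(1+|t+k|)^{10}}dt.
\]
Since $\Sigma\ll1$, Cauchy's inequality gives
\begin{equation}
\label{sob}
\sum_{\chi,k}K_\chi^2\cc(\chi,k)^{2\lambda}|z_{\chi,k}(y)|^2\ll e^{j+y}.
\end{equation}

\smallskip
We apply \eqref{LS1} to $z(0)$, using \eqref{norm} and \eqref{sob}. The sum of $|f(n)|^2/n$ over $e^{j+1}\leq n<e^{j+2}$ is then $O((j+2)^{6N+2})$. Therefore
\begin{equation}
\label{fup}
\sum_{n\leq e^y}\frac{|f(n)|^2}{n}\ll y^{6N+3}\qquad(y\geq1).
\end{equation}
As $8N>6N+3$, from \eqref{co2}, \eqref{fup} and Cauchy's inequality we deduce that
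\begin{equation}
\label{rest}
\sideset{}{^\flat}\sum_n\frac{a(n)}{n^{3/4}}f(n)\ll1.
\end{equation}

\smallskip
{\it Step 2. Choice of the scale.} Let $\delta=\theta\lambda-1/2$, so that $0<\delta<1/2$ by \eqref{par}. Put $M=e^{\delta J}$ and
\[
\Psi_\chi(u)=\sum_{m\leq M}\frac{a(m)\chi(m)}{m^{3/4}}\Phi_\chi(u+\log m).
\]
Since $\check a$ is the Dirichlet inverse of $a$, we have
\[
\begin{split}
\sum_{m\leq M}\frac{\check a(m)\chi(m)}{m^{3/4}}&\Psi_\chi(u+\log m)\\
&=\Phi_\chi(u)+\sum_{\substack{m,m'\leq M\\ mm'>M}}\frac{\check a(m)a(m')\chi(mm')}{(mm')^{3/4}}\Phi_\chi(u+\log mm').
\end{split}
\]
We take $\N(\cdot,J)$ of both sides. In the last sum one of $m,m'$ exceeds $\sqrt M$, so by \eqref{co1} and \eqref{norm} it contributes $O(J^{1-2N}J^{3N})$. On the other hand $\N(\Phi,J)\geq J^{3N}$. By \eqref{co1} there is therefore an $m\leq M$ with $\N(\Psi,J+\log m)\gg J^{3N}$.

\smallskip
From now on $j=\lfloor J+\log m\rfloor-1$ and $X=e^j$, so that $J-2\leq j\leq2J$. Let $z_{\chi,k}$ be the Fourier coefficients of $V(u-j)\Psi_\chi(u)$ on $[j,j+2\pi]$. The choice of $j$, together with \eqref{sob}, \eqref{co1} and Minkowski's inequality, gives
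\begin{equation}
\label{z}
\|z\|^2\gg j^{6N}\qquad\text{and}\qquad\sum_{\chi,k}K_\chi^2\cc(\chi,k)^{2\lambda}|z_{\chi,k}|^2\ll XM\ll X^{1+\delta}.
\end{equation}

\smallskip
{\it Step 3. Reduction to $\Xi_j^*$.} Let $z^*$ be the restriction of $z$ to $\Xi_j^*$. If $(\chi,k)\notin\Xi_j^*$, then either $\cc(\chi,k)>X^\theta$, or $\chi\in\E$ and $K_\chi\geq e^{c_\chi}>X$. In both cases $K_\chi\cc(\chi,k)^\lambda\geq X^{\theta\lambda}$. Since $2\theta\lambda=1+2\delta$ and $2\theta<1$, such pairs satisfy
\[
1+\cc(\chi,k)^{2\lambda}X^{-\lambda}\leq2X^{-1-2\delta}K_\chi^2\cc(\chi,k)^{2\lambda}.
\]
Thus \eqref{z} and \eqref{LS1} show that
\begin{equation}
\label{zstar}
\|z^*\|^2\gg j^{6N}\qquad\text{and}\qquad\sum_{p\in\PP_j}\frac{|D_z(p)-D_{z^*}(p)|^2}{p}\ll j^2X^{-\delta}.
\end{equation}
For $p\in\PP_j$ we have $p>M$, and
\[
V(\log p-j)g(p)-D_z(p)=V(\log p-j)\sum_{M<m<p}\frac{a(m)}{m^{3/4}}f(pm).
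\]
By Cauchy's inequality and \eqref{co1}, the square of the modulus of the last sum is $\ll j^{-4N}\sum_{m<p}|f(pm)|^2/m$. An integer has at most one representation $pm$ with $m<p$. Hence \eqref{fup} and \eqref{zstar} give
\begin{equation}
\label{approx}
\sum_{p\in\PP_j}\frac{|V(\log p-j)g(p)-D_{z^*}(p)|^2}{p}\ll j^{2N+3}.
\end{equation}

\smallskip
{\it Step 4. Choice of $w'$.} Let $\T$ be the set of $p\in\PP_j$ with $|D_{z^*}(p)|>X^{1/4}\|z^*\|$. By \eqref{LS1} we have $|\T|\ll j^2\sqrt X$. Then \eqref{LS2} shows that
\[
\sum_{p\in\T}\frac{|D_{z^*}(p)|^2}{p}\ll X^{\theta-1/2+2\ep}\|z^*\|^2.
\]
Since $\theta<1/2$, Lemma 5 and \eqref{zstar} give
\begin{equation}
\label{Y}
Y^2:=\sum_{p\in\PP_j\setminus\T}\frac{|D_{z^*}(p)|^2}{p}\geq\tfrac12j^{-B}\|z^*\|^2\gg j^{6N-B}.
\end{equation}
We define
\[
w'_p=\frac{i}{2}\,j^{-2N}\,V(\log p-j)\,\frac{\overline{D_{z^*}(p)}}{p^{1/4}Y}\qquad\text{for }p\in\PP_j\setminus\T,
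\]
and $w'_p=0$ for all other primes. For large $j$ we have $|w'_p|\leq j^{B/2-2N}\leq1/2$ and
\[
\sum_p\frac{|w'_p|^2}{\sqrt p}\ell(p)^{4N}\leq\frac14\Big(\frac{j+8}{j}\Big)^{4N}\leq1,
\]
so $w'\in\W$. By \eqref{approx}, \eqref{Y} and Cauchy's inequality,
\[
\Im\sum_p\frac{w'_p}{p^{3/4}}g(p)=\tfrac12j^{-2N}\big(Y+O(j^{N+3/2})\big)\gg j^{N-B/2}.
\]
If $K_0$, and hence $j$, is large enough, this exceeds the modulus of the sum in \eqref{rest}. This proves \eqref{claim}, and with it the Proposition. \qed

\medskip
To deduce Theorem 1 we take the local model
\[
U(w,x)=\frac{e^{x^3}}{1-wx}.
\]
Its coefficients have modulus at most $e$, and those of $1/U$ and $\log U$ are bounded as well. Hence for every $w\in\W$, the function $F_w$ and all its twists satisfy the Ramanujan bound and the Euler product axiom. No local factor of $F_w$ is a rational function of $p^{-s}$.

\smallskip
Take $m_\chi=0$ and $\gamma_\chi$ as in \eqref{gam}. This $\gamma$-factor has degree $d$ and conductor $c_\chi^d$. By Stirling's formula, uniformly in $\mu_\chi\geq1$, the left side of \eqref{ratio} is
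\[
\gg\big(c_\chi(\mu_\chi+|t|)\big)^{d\alpha}\geq\mu_\chi^{d\alpha-\lambda}\cc(\chi,t)^\lambda.
\]
Recall that $d\alpha>\lambda$. For $\chi\notin\E$ we put $\mu_\chi=\mu$. If $\mu$ is large, Lemma 7 (i) applies with $K_\chi=K_0$. For $\chi\in\E$ we choose $\mu_\chi\geq\mu$ so large that it applies with $K_\chi=K_0e^{c_\chi}$. Then \eqref{K} holds, and the Proposition provides $F=F_w$ such that every $\gamma_\chi F^\chi$ is entire of finite order and satisfies \eqref{FE}. Since $1/\gamma_\chi$ is entire of finite order, $F^\chi$ is entire and belongs to $\S$. \qed

\section{Proof of Theorem 2}

\smallskip
Now we take
\[
U(w,x)^{-1}=1-wx+(-1)^dx^{d-1}(x-\overline w).
\]
At a zero of this polynomial we have $|x|^{d-1}|x-\overline w|=|1-wx|$. But $|x-\overline w|-|1-wx|$ has the sign of $|x|-1$, so $|x|=1$. Thus
\[
U(w,x)=\prod_{\nu=1}^d(1-\alpha_\nu x)^{-1}\qquad\text{with}\quad|\alpha_\nu|=1,\quad\alpha_1\cdots\alpha_d=1,\quad\sum_\nu\alpha_\nu=w.
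\]
Since $d\geq5$, this is a local model. For $w\in\W$ let $\Pi_p$ be the unramified representation of $\GL_d(\mathbb Q_p)$ with $L(s,\Pi_p)=U(w_p,p^{-s})$. It is tempered and has trivial central character.

\smallskip
Let $k$ be a large even integer. Let $\Pi_\infty$ be unitarily induced from the discrete series representation of $\GL_2(\mathbb R)$ of weight $k$ and $d-2$ trivial characters. This representation is also tempered, with trivial central character. For $\Pi=\otimes_v\Pi_v$ we have
\[
c_\chi^{ds/2}\Lambda(s,\Pi\otimes\chi)=2(2\pi)^{(1-k)/2}\pi^{-(d-2)\mathfrak a/2}\,\gamma_\chi(s)F_w^\chi(s),
\]
where $\mathfrak a\in\{0,1\}$ is the parity of $\chi$ and
\[
\gamma_\chi(s)=c_\chi^{ds/2}(2\pi)^{-s}\pi^{-(d-2)s/2}\,\Gamma\Big(s+\frac{k-1}2\Big)\Gamma\Big(\frac{s+\mathfrak a}2\Big)^{d-2}.
\]
The $\Pi_p$ are unramified with trivial central character. Hence $\epsilon(s,\Pi\otimes\chi)=\omega_\chi c_\chi^{d(1/2-s)}$, where $\omega_\chi$ has modulus 1 and does not depend on $w$. Since $\Pi$ is unitary, the functional equation in Theorem 2 is exactly \eqref{FE} with these $\gamma_\chi$ and $\omega_\chi$.

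\smallskip
By Stirling's formula the left side of \eqref{ratio} is
\[
\gg c_\chi^{d\alpha}(k+|t|)^{2\alpha}(1+|t|)^{(d-2)\alpha}\geq k^{\min(2\alpha,\,d\alpha-\lambda)}\cc(\chi,t)^\lambda.
\]
For $\chi\notin\E$ we take $m_\chi=0$. If $k$ is large, Lemma 7 (i) applies with $K_\chi=K_0$. For $\chi\in\E$ we use Lemma 7 (ii) to choose $m_\chi$ so that $\HH(\gamma_\chi,\omega_\chi,m_\chi)$ is $K_0e^{c_\chi}$-admissible. The Proposition now gives $w\in\W$ for which (i) and (ii) hold.

\smallskip
Suppose, finally, that an automorphic representation agrees with $\Pi$ at almost all places. By Langlands \cite{Lan}, it is a constituent of a representation induced from cuspidal representations $\pi_1,\dots,\pi_r$. These are unitary, because almost all their Satake parameters have modulus 1. Let $\mathcal V$ be a sufficiently large finite set of places. By Jacquet and Shalika \cite{JS}, the partial $L$-function $L^{\mathcal V}(s,\pi_\nu\times\widetilde\pi_\nu)$ has a pole at $s=1$. By Shahidi \cite{Sha}, no $L^{\mathcal V}(s,\pi_\nu\times\widetilde\pi_{\nu'})$ vanishes there. Hence the product of these functions over all $\nu,\nu'$ is unbounded as $s\to1^+$. Its logarithm, however, is
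\[
\sum_{p\notin\mathcal V}\frac{|w_p|^2}{p^s}+O(1),
\]
and this is bounded because $w\in\W$. The contradiction proves (iii). \qed

\section{Proof of Theorem 3}

\smallskip
We may assume that $4<d<5$. Choose $\theta$ with $2/d<\theta<1/2$, and put $\eta=(1/2-\theta)/2$. The particular value $\theta=2/5+\eta$ was used only in the proof of Lemma 4. Elsewhere we needed only $1/4<\theta<1/2$ and $d\theta>2$. It is therefore enough to prove Lemma 4 with the present $\theta$ and $\eta$, and we do so with $\B_j=\emptyset$.

\smallskip
Under the Riemann Hypothesis $\Delta_v$ vanishes for $v<1/2$. Hence by \eqref{maj} every entry of $\mathbf M$ is $O(j^2X^{-1/2})$. The submatrix in Lemma 4 (ii) has $O(Q/c_\chi)$ rows and $O(Qc_\chi X^\eta)$ columns. The square of its Hilbert--Schmidt norm is therefore $\ll j^4Q^2X^{\eta-1}=j^4X^{-3\eta}$. The submatrix in (iii) has $O(QX^\eta)$ rows and columns, so its norm is $\ll j^2QX^{\eta-1/2}=j^2X^{-\eta}$. Both norms are at most $j^{-A_1}$ for large $j$, and the result follows. \qed

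\end{document}
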